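# Thread Pools with Keyed Tasks: Reachability in Petri Nets with Unordered Data

Claude

*Autonomous unpublished manuscript*

## Abstract

A task submitted to a thread pool often carries a *key*, such as a session identifier, which the program only stores and compares with other keys. The pending tasks then form a marking of a *Petri net with unordered data*. Asking whether the task buffer can be drained, or whether the program terminates under fair scheduling, leads to the reachability problem for these nets. Coverability has long been known to be decidable for them, while reachability has, to our knowledge, remained open.

We show that reachability is undecidable, and we determine exactly how many unbounded data places this takes. It is undecidable with two such places. It is decidable with one, even in the presence of any number of registers and ordinary counters. The undecidability proof obtains unboundedly many zero tests without fresh-name creation, by letting each test guarantee the soundness of the next. The decision procedure extends the Kosaraju–Lambert–Mayr decomposition to infinitely many symmetric counters, where the usual ranking argument fails. As a consequence, fair termination of thread pools, which is decidable for Boolean programs, becomes undecidable once tasks carry keys, even with one worker and no recursion.

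## 1 Introduction

In a *thread pool*, a fixed number of workers take tasks from an unordered buffer, and running tasks may submit new ones. Baumann, Majumdar, Thinniyam, and Zetzsche [1] showed that context-bounded safety of thread-pooled Boolean programs is EXPSPACE-complete. They also observed that fair termination is decidable, by way of reachability in vector addition systems with states (VASS). Both results rest on representing the buffer by finitely many counters, and they remark that even Boolean task parameters make safety harder.

We consider tasks with a parameter from an infinite domain, under the weakest useful assumption: parameters can be copied and tested for equality. There is no order on them and no operation that returns a fresh one. The buffer now has one counter for each task type and each key, and VASS give way to Petri nets with unordered data [15]. Without recursion, safety is a coverability question and remains decidable. Draining and fair termination require reachability.

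Reachability has resisted analysis for three prominent extensions of VASS: by a stack, by branching, and by unordered data. The first two were recently shown decidable [7, 2]. We show that the third is undecidable. Call a place a *bag* if it may contain unboundedly many tokens carrying data. Our main result is that **reachability is decidable with one bag and undecidable with two**.

With fresh names, undecidability is known [20]. One stores a counter as tokens carrying some name, and tests it for zero by abandoning the name. Any leftover token then makes the target unreachable. Without freshness, the net can return to the name later and remove the evidence. We overcome this by choosing all names in advance and using each zero test to certify that the *next* name will not return. With three bags this is short. With two bags, a leftover token looks like any other token, and we need a second phase that audits the first.

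For one bag, we decompose runs into strongly connected components, as in the classical algorithm for VASS. The obstacle is that decomposing one component can single out new names. These give other components new counters to decompose, which can single out further names. We show that with one bag this feedback stops. The main tool is an exchange argument that lets a distinguished name take over some of the work of an anonymous one.

**Related Work.** Nets with data were studied by Lazić et al. [15], who proved coverability decidable. Hofman et al. [8] constructed coverability trees for unordered data. Positive results are also known for the state equation [9], continuous reachability [6], and mutual reachability [10]. Kamiński and Lasota [10, 11] state general reachability as open. In [11] they study VASS that are invariant under permutations of finitely many counters. The connection between fair termination of asynchronous programs and Petri net reachability is due to Ganty and Majumdar [4].

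We use several earlier ideas. The decomposition and the iteration argument are those of Mayr, Kosaraju, and Lambert [18, 13, 14], with graphs of $\omega$-configurations as in [17]. Kamiński and Lasota [10] adapted this method to data and registers for mutual reachability. Our accelerations follow [8], and our last step uses a theorem of Ghosh, Hofman, and Lasota [5]. Testing by abandoning a name comes from Rosa-Velardo and de Frutos-Escrig [20], and the prime-power encoding of counters from Minsky [19].

## 2 A Model of Keyed Task Buffers

### 2.1 Data VASS

**Syntax.** Fix a countably infinite set $\mathbb A$ of *names*. A *data VASS* has finitely many control locations, $r$ registers, a finite set $\Pi$ of *plain counters*, and $d$ *bags*. Its *counters* are the plain counters and the pairs consisting of a bag and a name. A *state* is a location together with the register contents. Each register is empty or contains a name.

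There are finitely many *rules* $(q,\delta,q')$. Here $q,q'$ are states, and the *effect* $\delta$ maps counters to integers, almost all zero. The *transitions* are the images of the rules under permutations of $\mathbb A$.

**Semantics.** A *configuration* $(q,u)$ consists of a state and a map from counters to $\mathbb N$ that is zero almost everywhere. A transition $(q,\delta,q')$ leads from $(q,u)$ to $(q',u+\delta)$ if $u+\delta\ge0$. A rule can thus require the names it mentions to be distinct. It cannot require a name to be absent from a bag.

**Modelling nets.** A transition of a Petri net with unordered data consumes and produces tokens labelled by variables, with distinct variables instantiated by distinct names. A data VASS is such a net. Locations and plain counters become places whose data is ignored, registers become places with at most one token, and bags become unrestricted places. Conversely, a net becomes a data VASS if we split each transition into a consuming and a producing step and keep its names in registers in between.

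**Modelling programs.** A *keyed program* is a thread-pooled Boolean program as in [1], with $N$ workers and context bound $K$, extended by finitely many global and local variables over $\mathbb A$. These variables can be copied, compared for equality, and assigned an arbitrary name. A task of a *keyed type* is spawned with one name as its argument. Tasks of other types have no argument. An infinite run is *fair* if every worker that can move eventually does, and an instance of every pending task, with the same type and key, is eventually picked.

### 2.2 Decision Problems and Main Results

The *reachability problem* is the following.

> **Given:** A data VASS and two configurations, the *source* and the *target*.
>
> **Question:** Is there a run from the source to the target?

**Theorem 2.1 (One Bag).** *Reachability is decidable for data VASS with one bag and arbitrarily many registers and plain counters.*

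**Theorem 2.2 (Two Bags).** *Reachability is undecidable for data VASS with two bags, two registers, and one plain counter. In particular, it is undecidable for Petri nets with unordered data.*

For a keyed program, *draining* asks whether a given Boolean global state can be reached with idle workers and an empty buffer. *Fair termination* asks whether the program has no fair infinite run.

**Corollary 2.3 (Keyed Thread Pools).** *Draining and fair termination are undecidable, even for $N=1$, $K=0$, two keyed task types, and tasks without loops or recursion. For non-recursive programs with one keyed task type, draining is decidable for all $N$ and $K$.*

### 2.3 Outline of the Proofs

Theorem 2.1 takes three steps. The **first step** (Section 3) describes sets of runs by *schemes* and gives a condition under which the existence of a run reduces to linear equations. The **second step** (Section 4) decomposes schemes that violate this condition. The **third step** (Section 5) shows that the decomposition terminates.

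Section 6 proves Theorem 2.2 and Corollary 2.3. The proof of Theorem 2.2 can be read independently.

## 3 Schemes and Their Linear Constraints

In Sections 3–5 we fix a data VASS with one bag, a source, and a target. The counters are then $\Pi\cup\mathbb A$. Let $\kappa$ bound the number of names in a transition, including register contents. We write $\mathrm{eff}(p)$ for the effect of a path $p$, $\mathrm{eff}_a(p)$ for its effect on the counter $a$, and $\mathbf e_a$ for the unit vector of $a$.

### 3.1 Preliminaries: Orbits and Components

For finite $S\subseteq\mathbb A$, an *$S$-permutation* is a permutation of $\mathbb A$ that fixes $S$ pointwise. This gives the notions of *$S$-orbit* and *$S$-invariant* set. We use the following standard facts [3].

- Finite unions of orbits are closed under products.
- An $S$-orbit splits into finitely many $S'$-orbits for each finite $S'\supseteq S$.
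- A set that is $S$-invariant and $S'$-invariant is $(S\cap S')$-invariant.

Orbits are represented by members. Boolean operations, products, and transitive closures of finite unions of orbits are computable.

An *$\omega$-configuration* pairs a state with a map $\Pi\cup\mathbb A\to\mathbb N\cup\{\omega\}$ that takes one *default* value, $0$ or $\omega$, on almost all names. It *holds* the names in its registers. A name *occurs* in it if the name is held or has a non-default value. Transitions act as usual, with $\omega+n=\omega$.

A *graph* $G$ has $\omega$-configurations as nodes, all with the same set $I(G)$ of $\omega$-counters, and some steps between them as edges. It comes with a finite *support* $S(G)\subseteq\mathbb A$ such that its nodes and edges form finitely many $S(G)$-orbits. Hence $I(G)$ contains all names outside $S(G)$ or none of them. We call $G$ *open* in the first case and *closed* in the second. The *own counters* of $G$ are those in $I(G)\cap(\Pi\cup S(G))$.

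A configuration or $\omega$-configuration *lies over* a node if it becomes that node when the counters in $I(G)$ are set to $\omega$. We use the same phrase for steps and paths. A path in the quotient of $G$ by orbits can be lifted to $G$, starting from any node in its first orbit. A *component* is a strongly connected graph.

**Lemma 3.1.** *Each strongly connected component of a graph $G$ is a component whose support can be taken to be $S(G)$ together with the names that occur in all its nodes. The number of these components met by a path is at most the number of $S(G)$-orbits of nodes.*

*Proof.* An $S(G)$-permutation that fixes the names of a node preserves its strongly connected component. Intersecting over the nodes gives the first claim.

Suppose a path $p$ leads from $v$ to $\pi v$ for an $S(G)$-permutation $\pi$. We may assume that $\pi$ has finite order. Then $\pi p,\pi^2p,\dots$ lead back to $v$. So distinct components on a path contain no nodes from the same orbit. ∎

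### 3.2 Usable Edges and Positive Counters

A *scheme* is a sequence
$$\xi=G_0\,t_1\,G_1\cdots t_k\,G_k$$
of components, each with an entry node and an exit node. Each $t_i$ is a transition or an idle step from the exit state of $G_{i-1}$ to the entry state of $G_i$. A *run of $\xi$* is a run $p_0t_1p_1\cdots t_kp_k$ from the source to the target in which $p_i$ lies over a path of $G_i$ from entry to exit.

*Junction $i$* is the position between $G_{i-1}$ and $G_i$. Junctions $0$ and $k+1$ are the two ends. Let $D$ be the finite set of names in the supports, entry and exit nodes, transitions $t_i$, source, and target.

A *flow* $\varphi=(\varphi_0,\dots,\varphi_k)$ assigns rational weights, almost all zero, to the edges of each $G_i$. Its *load* at junction $i$ is $\sum_{j<i}\mathrm{eff}(\varphi_j)$. The flow is *balanced* if

- each $\varphi_i$ is a circulation,
- the load at each inner junction $i$ vanishes outside $I(G_{i-1})\cap I(G_i)$, and
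- the load at junction $k+1$ is zero.

A balanced flow is *homogeneous* if all its weights and loads are nonnegative.

An edge is *usable* if some homogeneous flow gives it positive weight. A counter is *positive* at a junction if some homogeneous flow gives it positive load there. Both notions are $D$-invariant. A junction is *loaded* if the names outside $D$ are positive there. Both neighbours of a loaded junction are open.

Every usable edge lies on a cycle of usable edges. Homogeneous flows are closed under addition, and adding a large one gives the following principle.

> **(★)** Suppose a balanced flow has negative weights only on usable edges, and negative loads only on counters that are positive at the junction in question. Then every edge with positive weight is usable, and every counter with positive load at a junction is positive there.

**Lemma 3.2.** *The usable edges and positive counters are computable. One can compute $n$ such that every run of $\xi$ uses at most $n$ unusable edges and, at every entry and exit, has at most $n$ tokens in total on counters that are not positive there.*

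*Proof.* Take one nonnegative variable for each $D$-orbit of edges of each component. Sum Kirchhoff's equations for an entry-to-exit path over each orbit of nodes. Sum the counter values at each entry and exit over each orbit of counters. Require the latter sums to be nonnegative and to agree with the finite entries of the entry and exit nodes, and with the target at the end. This defines a finite-dimensional polyhedron containing the edge counts of every run.

Every homogeneous flow sums to a solution of the homogenized system. Conversely, take such a solution and a large finite $W\supseteq D$. Spread the weight of each orbit uniformly over its members whose names lie in $W$. The resulting node imbalances and loads are constant on each orbit within $W$. Since their sums satisfy the homogenized constraints, so do the individual values. We thus obtain a homogeneous flow.

Linear programming therefore determines the usable edges and positive counters. The quantities in the statement vanish on the recession cone of the polyhedron, so they have a computable bound. ∎

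### 3.3 A Sufficient Condition

A *marking* of $\xi$ chooses $\omega$-configurations $x_i$ and $y_i$ over the entry and exit nodes of each $G_i$. Their $\omega$-counters must be exactly those that are positive at junctions $i$ and $i+1$, respectively. Their finite entries must obey the bound of Lemma 3.2. Moreover, $x_0$ is the source and $y_k$ is the target. There are finitely many markings up to $D$-permutations, and every run *matches* one on the finite entries.

A path is *executable* from an $\omega$-configuration if it makes no finite entry negative. We call $x_i$ *pumpable* if the following holds for each $c\in I(G_i)$ with $x_i(c)$ finite: some cycle at the entry node is executable from $x_i$, increases $c$, and decreases no finite entry. Pumpability of $y_i$ is defined in the same way in the reversed graph.

**Lemma 3.3.** *Suppose all edges are usable and all $x_i,y_i$ are pumpable. Then one can decide whether a run of $\xi$ matches the marking.*

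*Proof.* Consider the linear equations on edge weights that express Kirchhoff's law for entry-to-exit paths and agreement with the finite entries of the marking. They form a system that is invariant under the permutations fixing a finite set of names and has finitely many orbits of unknowns and equations. For such systems, it is decidable whether there is an integer solution with finitely many nonzero entries [5]. A matching run gives such a solution. We prove the converse.

Fix a solution, and restrict all components and counters to a large finite set $W$ of names that includes those of the scheme, marking, and solution. Up to symmetry, there are finitely many pairs of nodes, edges, and counters. So each required connecting path, homogeneous flow, or pumping cycle needs only boundedly many additional names and can be found within $W$.

We obtain an integral homogeneous flow $\varphi$, with loads $h_i$, that is positive on every edge and every positive counter of the restriction. Concatenating pumping cycles gives a cycle $u_i$ that increases all finite entries of $x_i$ in $I(G_i)$. Dually, we obtain a cycle $v_i$ for $y_i$. Identify paths with their edge counts, and scale $\varphi$ so that

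- $\varphi_i-u_i-v_i\ge1$ on all edges, and
- $h_i+\mathrm{eff}(u_i)\ge1$ and $h_{i+1}-\mathrm{eff}(v_i)\ge1$ on $I(G_i)$.

Add a multiple of $\varphi$ to the solution to make all its weights positive. By Euler's theorem, it is realized by entry-to-exit paths $\sigma_i$. Likewise, $\varphi_i-u_i-v_i$ is realized by a cycle $w_i$ at the entry node.

Take $p_i=u_i^mw_i^m\sigma_iv_i^m$. Counters outside $I(G_i)$ have the values recorded in the nodes. Finite entries of $x_i$ stay nonnegative during $u_i^m$, and dually during $v_i^m$. In every other case, a counter of $I(G_i)$ interpolates linearly, up to a constant, between values that are at least $m$. For large $m$, this is a matching run. ∎

## 4 From Arbitrary Schemes to Pumpable Ones

### 4.1 Visits and Pumping

Let $G$ be an open component and $g\notin S(G)$. A *visit* of $g$ is a nonempty path whose inner nodes all hold $g$ and whose end nodes do not. The visit is *gaining* if its effect on $g$ is positive, and *losing* if that effect is negative. We say that $G$

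- *gains* if it has a gaining visit;
- *loses* if it has a losing visit;
- *starts* if it has a gaining visit in which every prefix has nonnegative effect on $g$;
- *clears* if it has a losing visit in which every suffix has nonpositive effect on $g$.

Thus $G$ starts if it can give tokens to a name that has none, and clearing is the reverse notion. Closed components have none of the four properties.

If a cycle has positive effect on a name outside the support, then $G$ gains. Indeed, start at a node not holding that name, go to the cycle, repeat it many times, return, and split the resulting path into visits. The same holds for losses.

We use the following consequence of the Karp–Miller construction [12].

> **(KM)** For an ordinary VASS with an initial $\omega$-configuration, one can compute $n$ with the following property. If a run ends in state $q$, and each counter of a set $F$ exceeds $n$ somewhere along it, then there are runs ending in $q$ with all counters of $F$ simultaneously arbitrarily large. Whether the latter runs exist is decidable.

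**Lemma 4.1.** *Let $x$ be the entry of a component $G$ in a marking. Assume that $G$ is closed, or starts, or has a loaded entry junction. One can effectively either confirm that $x$ is pumpable, or compute $n$ such that every path executable from $x$ satisfies one of the following.*

*(a) Some counter $c\in I(G)$ with $x(c)$ finite stays at most $n$. If $G$ starts, then $c$ is an own counter.*

*(b) $G$ starts, and the path consists of two parts, one of which may be absent. During the first, the names outside some fixed set of $n$ names have at most $n$ tokens in total. During the second, some name outside $S(G)$ is held by every node.*

*Proof.* Write $S=S(G)$. Suppose first that $G$ does not start. Then the counters in $I(G)$ that are finite in $x$ form a finite set $F\subseteq\Pi\cup D$. Apply (KM) to the VASS with counters $F$ whose states are the $D$-orbits of nodes. If all of $F$ can be made large simultaneously, append a shortest path to the entry node, which is an orbit by itself. This shows that $x$ is pumpable. Otherwise (a) holds.

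Now suppose that $G$ starts. Compute $\mu\ge\kappa$ such that, for every set $W$ of $\mu$ names outside $S$,

- the restriction of $G$ to names in $S\cup W$ is strongly connected, and
- each $g\notin S\cup W$ has a visit within $S\cup W\cup\{g\}$ witnessing that $G$ starts.

Call an $\omega$-configuration $z$ *rich* if at least $\mu+r$ names outside $S$ have value $\omega$. Call it a *limit* if, for every $m$, some path executable from $x$ ends over the same node with values at least $\min(z,m)$.

*Paths from a rich limit.* Let $z$ be a rich limit, and let $T$ be the set of names outside $S$ that it holds. Choose a set $W$ of $\mu$ names outside $S\cup T$ with value $\omega$. Consider the VASS whose states are the $(S\cup T)$-orbits of nodes and whose counters are $T$ and the own counters, initialized as in $z$. Its runs lift to paths within $S\cup T\cup W$ that are executable from $z$.

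Suppose this VASS can reach states holding no name of $T$ with all own counters arbitrarily large. We may assume that the lifted paths end in one node $v$. Fix a return path from $v$ to the entry node and a counter $c$ to be pumped. Consider the finitely many names outside $S\cup W$ that occur on the return path, have a nonzero finite value in $x$, or equal $c$. Each can be given any fixed number of tokens by repeating its witnessing visit, joined to $v$ by paths within $S\cup W$. Do this, and then follow the return path. The cost on the own counters and on $W$ is a fixed amount, and these counters can be made arbitrarily large beforehand. Since $z$ is a limit, $x$ is pumpable.

Suppose the VASS cannot do this. Take a path executable from $z$ in which no name of $T$ is held throughout. From the first moment at which a name of $T$ is not held, replace it by a new name. This gives a run of the VASS that ends in a state holding no name of $T$ and has the same own-counter values. By (KM), some own counter that is finite in $z$ stays below a computable bound.

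*Paths up to a rich limit.* If $x$ is rich, we are done. Otherwise, build a tree with root $x$ in which rich labels are leaves. At any other label $z$, look for a proper ancestor $z'$ with the same $\omega$-counters and an $S$-permutation $\pi$ such that $\pi z'\le z$ and both lie over the same node.

- If $\pi z'=z$, then $z$ is a leaf.
- If $\pi z'<z$, then $z$ has one child, obtained by setting the strictly larger entries to $\omega$.
- If there is no such ancestor, the children of $z$ are its successors in $G$, up to permutations fixing $S$ and the names in $z$.

All labels are limits. To check the second case, let $p$ lead from $z'$ to $z=\pi z'+\delta$, and take $\pi$ of finite order $\ell$. Then $\pi p,\dots,\pi^\ell p$ lead from $z$ to $z+\delta+\pi\delta+\dots+\pi^{\ell-1}\delta$, and this can be repeated.

A branch acquires only boundedly many new $\omega$-entries before becoming rich. Dickson's and Higman's lemmas rule out an infinite part of a branch on which the third case always applies. Hence the tree is finite.

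Up to $S$-permutations, every path executable from $x$ can be followed in the tree until it ends or meets a rich label. At a leaf of the first kind, we continue from the ancestor. The set of $\omega$-counters only grows along the way, and the finite entries are exact. So this prefix qualifies as the first part in (b). Now apply the previous analysis to each of the finitely many rich labels. An own counter that is finite in such a label is finite in $x$ and bounded on the prefix as well, which gives (a) or (b). ∎

### 4.2 The Algorithm

A graph $H$ *refines* $G$ if $S(H)\supseteq S(G)$, $I(H)\subseteq I(G)$, and $H$ lies over $G$. Besides subgraphs, we use two refinements.

- $G[c\le n]$ records in its nodes the value, at most $n$, of the counter $c$. If $c$ is a name, it is added to the support.
- $G[W,n]$, for finite $W\supseteq S(G)$, records the values of all names outside $W$, with sum at most $n$. It is closed and has support $W$.

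Suppose the factor in $G$ of every run under consideration can be cut into boundedly many pieces, separated by transitions or idle steps. Suppose also that each piece lies over a graph from a family of refinements with finitely many $D$-orbits. By Lemma 3.1, we can then *replace* $G$ by sequences of strongly connected components of these graphs, of bounded length. Up to $D$-permutations, this yields finitely many schemes, and every run under consideration is, up to such a permutation, a run of one of them.

The initial schemes arise in this way from the graph of all states, with all counters set to $\omega$. To each scheme, the algorithm applies the first of the following steps that applies to some component $G$.

**Step 1 (a dominant name).** Let $a\notin S(G)$ and $g\notin D\cup\{a\}$. Call $a$ *gain-dominant* if $G$ gains and
$$\mathrm{eff}_a(p)\ge\mathrm{eff}_g(p)$$
for every path $p$ of usable edges whose end nodes hold neither $a$ nor $g$. Call $a$ *loss-dominant* if $G$ loses and the reverse inequality holds for all such paths. The choice of $g$ is irrelevant. Both conditions can be checked in the finite weighted graph of $(D\cup\{a,g\})$-orbits.

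If there is a dominant name $a$, replace $G$ using its subgraph of usable edges, with support $D\cup\{a\}$.

**Step 2 (an unusable orbit).** If some $S(G)$-orbit contains only unusable edges, replace $G$ using the subgraph without this orbit, with support $S(G)$.

**Step 3 (names that stay empty).** Suppose $G$ is open, does not start, and its entry junction is not loaded. Replace $G$ using graphs $G[W,n]$, as justified below. Proceed dually if $G$ is open, does not clear, and its exit junction is not loaded.

**Step 4 (an unusable edge).** If $G$ has an unusable edge, replace it using its subgraph of usable edges. As support, take the least $S'\supseteq S(G)$ for which this subgraph is $S'$-invariant.

**Step 5 (pumping).** If none of the above applies, consider each marking in turn. If all its entries and exits are pumpable, apply Lemma 3.3. Otherwise, Lemma 4.1 or its dual provides a bound for some component $G$. Replace $G$ using $G[c\le n]$ for paths of kind (a). For paths of kind (b), use $G[W,n]$ followed by the subgraph of nodes holding a name $a\notin S(G)$, with support $S(G)\cup\{a\}$. The marking is not retained in the new schemes.

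Lemma 3.2 justifies Steps 1, 2, and 4. For Step 3, let $W$ consist of $D$ and the boundedly many other names that have tokens at the entry. A name outside $W$ has no tokens between its visits, since $G$ does not start. Its value during a visit is bounded too. Otherwise, a shortest continuation to a node not holding it would witness that $G$ starts. At most $r$ names are held at once, so the total outside $W$ has a computable bound.

The algorithm accepts if some application of Lemma 3.3 finds a run. Every run of a scheme is a real run, and each replacement preserves the existence of one. The search tree is finitely branching. Theorem 2.1 therefore follows from the next theorem by König's lemma.

## 5 The Decomposition Terminates

**Theorem 5.1.** *There is no infinite sequence of schemes in which each arises from its predecessor by a step of the algorithm.*

If supports never grew, termination would follow as for VASS. We control their growth using three lemmas. The first two show when names can be exchanged, and the third limits the applications of Step 1.

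### 5.1 Exchanging Names

**Lemma 5.2.** *Suppose Steps 1 and 2 do not apply to a scheme, and let $G$ be one of its components.*

*(i) Let $e$ be usable, $a\notin S(G)$, and let $g\notin D\cup\{a\}$ not occur in $e$. Then replacing $a$ by $g$ in $e$ gives a usable edge.*

*(ii) Every edge in which no name of $D\setminus S(G)$ occurs is usable.*

*Proof.* Let $\tau$ swap $a$ and $g$. Choose a usable cycle $\gamma$ through $e$. By $D$-invariance, we may assume that $g$ does not occur in it. With $v=\mathrm{eff}_a(\gamma)$, the circulation $\tau\gamma-\gamma$ has effect $v(\mathbf e_g-\mathbf e_a)$. If $v=0$, then (★) proves (i).

If $v>0$, then $G$ gains. Since $a$ is not gain-dominant, there is a usable path $p$ whose end nodes hold neither name and for which $t=\mathrm{eff}_g(p)-\mathrm{eff}_a(p)>0$. The paths $p$ and $\tau p$ have the same end nodes. Thus
$$t(\tau\gamma-\gamma)+v(\tau p-p)$$
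is a circulation with effect zero that subtracts only usable edges. By (★), $\tau e$ is usable. The case $v<0$ is symmetric.

For (ii), the $S(G)$-orbit of the edge has a usable member. Use (i) to replace its names in $D\setminus S(G)$ one at a time. The result lies in the $D$-orbit of the given edge. ∎

**Lemma 5.3.** *Suppose Steps 1 and 2 do not apply. Let $C\subseteq\mathbb A$ be finite and $i\le j\le l$. Assume that*

- *$G_i$ starts, $G_l$ clears, and the junctions $i+1,\dots,l$ are loaded;*
- *the supports of $G_i,G_j,G_l$ are contained in $C$;*
- *$\mathbb A\setminus C\subseteq I(G_m)$ for $i\le m\le l$.*

*Then every name outside $C$ is positive at the junctions $i+1,\dots,l$, and the set of usable edges of $G_j$ is $C$-invariant. The latter also holds for every closed component with support in $C$.*

*Proof.* Let $a\notin C$ and $g\notin C\cup D\cup\{a\}$, and let $\tau$ swap them. Choose a gaining visit $p^+$ of $g$ in $G_i$ and a losing visit $p^-$ of $g$ in $G_l$. Rename them so that their names outside the respective supports avoid $D\cup\{a\}$. Both are usable by Lemma 5.2(ii).

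Positive multiples of $\tau p^+-p^+$ and $\tau p^--p^-$ give circulations $\psi^+$ and $\psi^-$ with effects $\mathbf e_a-\mathbf e_g$ and $\mathbf e_g-\mathbf e_a$. The flow $\psi^++\psi^-$ is balanced. Its load is $\mathbf e_a-\mathbf e_g$ at the junctions $i+1,\dots,l$ and zero elsewhere. By (★), $a$ is positive at these junctions.

Next, let $e$ be a usable edge of $G_j$ in which $a$ does not occur. By Lemma 5.2(i), it lies on a usable cycle $\gamma$ in which $a$ does not occur. Put $v=\mathrm{eff}_g(\gamma)$, and consider
$$\tau\gamma-\gamma+v\psi^-\quad(v\ge0),\qquad\quad \tau\gamma-\gamma+|v|\psi^+\quad(v<0).$$
This flow satisfies the hypothesis of (★), so $\tau e$ is usable. In a closed component, $v=0$ and the circulations $\psi^\pm$ are not needed.

Together with Lemma 5.2(i), this shows that replacing a name outside $C$ by a new name outside $C\cup D$ neither creates nor destroys usability. Such replacements take any two edges of one $C$-orbit into the same $(C\cup D)$-orbit. ∎

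In particular, **Step 4 never replaces a component that is closed, or that both starts and clears**. For such a component, take $C=S(G)$ and $i=j=l$. The usable edges then form an $S(G)$-invariant set that meets every orbit.

### 5.2 Dominant Names

Assume, for contradiction, that there is an infinite sequence of schemes. Its components form an infinite, finitely branching forest, in which the children of a component are those that replace it.

Let $f(G)$ be the largest number of names outside $S(G)$ that occur in a node. The *type* of $G$ is a pair, ordered lexicographically. Its first entry is $1$ if $G$ is open and $0$ otherwise. Its second entry is $f(G)$ plus the number of properties among *gains, loses, starts, clears* that $G$ has.

Types never increase from parent to child. Indeed, visits in a child project to visits in its parent, and $f$ can increase only when an open component has a closed child. A child of the same type therefore has the same value of $f$ and the same four properties.

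Call a child *regular* if it has the type of its parent and was not created by Step 1. If Lemma 3.1 adds a name to the support, or a subgraph is restricted to nodes holding a name outside the support, then $f$ decreases. Inspecting the steps now gives:

> **(R)** The support of a regular child can grow only through Step 4, or through a refinement $G[c\le n]$ in Step 5. If it does not grow, then the pair (number of own counters, number of edge orbits) decreases lexicographically.

**Lemma 5.4.** *On every infinite path of the forest, all but finitely many children are regular.*

*Proof.* The type is eventually constant. Suppose Step 1 occurs infinitely often after that, say with gain-dominant names $a_1,a_2,\dots$. The loss-dominant case is symmetric. Let $D_i$ be the set $D$ at the $i$-th of these steps. Since supports only grow, $a_j\notin D_i\cup\{a_i\}$ for $j>i$.

Take a component on the path after $m=\kappa(2r+1)$ such steps. It gains, so it has a gaining visit $p$ of a name $g$ outside its support. For each $i\le m$, the path $p$ lies over a path that was usable at step $i$.

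The end nodes of $p$ hold at most $2r$ names. So some $a_i$ with $m-2r\le i\le m$ is held by neither. By dominance, $\mathrm{eff}_{a_i}(p)\ge\mathrm{eff}_g(p)>0$. Hence some subpath of $p$ is a gaining visit of $a_i$.

Repeat the argument with this subpath, with $a_i$ in place of $g$, and with the indices below $i$. After $\kappa$ repetitions we have nested gaining visits of $\kappa+1$ distinct names. A transition of the innermost visit mentions all of them, contradicting the choice of $\kappa$. ∎

### 5.3 Proof of Theorem 5.1

Only finitely many components in the forest both start and clear. Indeed, all ancestors of such a component do the same, so infinitely many would give an infinite path of them. By Lemma 5.4, this path is eventually regular. Step 4 does not occur on it, and its refinements $G[c\le n]$ record only own counters. This contradicts (R).

**Fixing a finite set of names.** Choose an infinite path of the forest. Pass to a scheme so late that the rest of this path is regular, and that no component that both starts and clears is ever replaced again.

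Call a component *lasting* if every later scheme contains either the component itself or a descendant reached through regular children only. Leaves are lasting. By Lemma 5.4, every infinite path also meets a lasting component. By König's lemma, the topmost lasting descendants of the current components, including those components that are already lasting, form a finite set. Call them *roots*.

Pass to a scheme by which all roots have appeared, and let $C$ be its set $D$. From now on, every scheme splits into consecutive *blocks*, each consisting of the descendants of one root. A *representative* is a component that is its root or descends from it through regular children only. Every block always has a representative. Our infinite path consists of representatives.

A *corridor* is a factor $G_i\cdots G_l$ in which $G_i$ is a representative that starts, $G_l$ is a representative that clears, and all inner junctions are loaded. We prove by induction that all later schemes satisfy:

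1. Every representative has its support in $C$.
2. Every component $G$ in a corridor satisfies $\mathbb A\setminus C\subseteq I(G)$.

By (1), the support is eventually constant on our infinite path. This contradicts (R) and proves the theorem.

**Finding corridors.** We first show that, when Step 3 does not apply, every open representative $R$ lies in a corridor. By symmetry, it suffices to find the left end. If $R$ starts, take $R$ itself.

Otherwise its entry junction is loaded, so its left neighbour is open. Continue left across loaded junctions to the nearest component $G$ that starts. It exists because junction $0$ is not loaded. The root of $G$ starts and that of $R$ does not, so $G$ lies in an earlier block.

If the root of $G$ also clears, it has never been replaced, and $G$ is a representative. Otherwise, no component of that block clears. Take a representative $R'$ of the block. It starts, so it is not to the right of $G$. Since Step 3 does not apply, its exit junction is loaded, the next component is open, and so on up to $G$. Thus $R'$ is a suitable left end.

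**The induction.** Initially, (1) holds by the choice of $C$, and (2) holds because components in a corridor are open.

Homogeneous flows of a new scheme project to homogeneous flows of its predecessor. Representatives are unchanged or are regular children of representatives. Hence each new corridor projects to an old one. It remains to examine how supports grow and how names leave the set $I$ of an open component.

Steps 1–3 enlarge the support of no regular child. Steps 1–4 give every open child the set $I$ of its parent.

If Step 4 replaces a representative, that representative is open and lies in a corridor. By Lemma 5.3, its usable edges form a $C$-invariant set. So its regular children have support in $C$.

Finally, suppose Step 5 uses $G[c\le n]$ for a name $c$, where $G$ is a representative or lies in a corridor. We show $c\in C$, which preserves both invariants. By symmetry, assume that pumping failed at the entry. Then $c$ is not positive at the entry junction.

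- If $G$ is a representative that is closed or starts, then $c\in S(G)\subseteq C$.
- Otherwise, $G$ lies in a corridor and is not its left end. By Lemma 5.3, all names outside $C$ are positive at its entry junction. Again $c\in C$.

This completes the induction, and with it the proofs of Theorems 5.1 and 2.1. ∎

## 6 Reachability with Two Bags Is Undecidable

### 6.1 The Idea with Three Bags

Take bags $L_0,L_1,X$. Choose a name $a_0$ and put some tokens with other names into $L_0$. For each of them, put an $a_0$-token into $X$.

In round $i$, remove one token from $L_{i\bmod2}$ and call its name $a_{i+1}$. Pay for this with an $a_i$-token from $X$. Then move tokens from $L_{i\bmod2}$ to the other list, checking that each name differs from $a_{i+1}$. With every move, replace an $a_i$-token in $X$ by an $a_{i+1}$-token.

Suppose the run ends with $X$ empty. The name $a_0$ is in neither list, so it never pays again after round $0$. That round must therefore spend all its tokens, which means that it checks the entire list. Hence $a_1$ is now in neither list, and the argument repeats. All $a_i$ are distinct, and every round is exact.

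**The challenge with two bags.** Without $X$, the counting tokens must share bags with the lists, and leftover ones could pass as list entries. We therefore make every move of a list entry from the first bag to the second destroy a token of the same name. A later *audit* demands that each $a_i$ still has all the tokens it had when its round began. The soundness of the two phases is proved by a single induction.

### 6.2 The Construction

We reduce from halting of a deterministic two-counter machine started with both counters zero [19]. A positive integer $2^x3^yw$ with $\gcd(w,6)=1$ encodes the counter values $x,y$.

Let $A=\{25,50,\dots,150\}$. For a non-halting location $s$ and $\alpha\in A$, we define a location $\mathrm{next}(s,\alpha)$ and a ratio $\lambda(s,\alpha)$. Let $p\in\{2,3\}$ be the prime of the counter used at $s$.

- For an increment, take the successor location and $\lambda=p/25$.
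- For a test with $p\mid\alpha$, take the decrementing branch and $\lambda=1/(25p)$.
- For a test with $p\nmid\alpha$, take the zero branch and $\lambda=1/25$.

If $n\equiv\alpha\pmod{150}$ encodes the current counter values, then $\lambda n$ encodes the next ones. In every case, $\lambda<1/6$, and $\lambda\alpha$ and $150\lambda$ are positive integers.

The data VASS has bags $P,Q$, registers $a,b$, and a plain counter $c$. Its control location stores $s$, $\alpha$, and $\lambda$. Each of the following operations is one transition, so the name $z$ needs no register. We always require $z\ne a$.

```
gen(z):   P(z) += 1;             P(a) += 2;  c += 1
keep(z):  P(z) -= 2; Q(z) += 1;  P(a) -= 2;  Q(a) += 2
drop(z):  P(z) -= 1;             P(a) -= 2;  Q(a) += 2
back(z):  Q(z) -= 1; P(z) += 1;  P(a) -= 2;  Q(a) += 2
load:     c -= 1;     Q(a) -= 2;    P(a) += 1
pass(x):  P(a) -= x;  Q(b) -= 2λx;  P(b) += λx
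```

For $x\in A$, the macro `shrink(x)` is

```
λx times:        keep(b); keep(b); keep(z) with z ≠ b
(x - 6λx) times: drop(z)
```

It removes exactly $x$ tokens with names other than $a$ from $P$.

In the program below, `loop` repeats its body any number of times, and $z$ is chosen anew for every operation.

```
GENERATE:  choose a
           gen(z);  loop { gen(z) six times }

CONVERT:   s := initial location
           while s ≠ halt:
               choose b ≠ a and α in A;  λ := λ(s,α)
               shrink(α);  loop shrink(150)
               loop back(z)
               a := b;  s := next(s,α)
           loop drop(z)

AUDIT:     choose a
           load;  loop load
           s := initial location
           while s ≠ halt:
               choose b ≠ a and α in A;  λ := λ(s,α)
               pass(α);  loop pass(150)
               a := b;  s := next(s,α)
           loop { P(a) -= 1 }
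           empty both registers
```

The source and target are the beginning and end of this program, with empty registers and all counters zero.

In either of the last two phases, *stage $i$* is the moment of the $(i+1)$-st test of the while-condition. *Round $i$* is the iteration that follows, or the closing loop if the test fails.

### 6.3 Proof of Theorem 2.2

**From halting to reachability.** Suppose the machine halts after $T$ steps. Starting from $n_0=25^T$, the ratios above give encodings $n_0,\dots,n_T$ of its counter values. Choose distinct names $a_0,\dots,a_T,e$, and define multisets of names by
$$M_T=n_T\cdot e,\qquad M_i=4n_{i+1}\cdot a_{i+1}+2M_{i+1}+(n_i-6n_{i+1})\cdot e .$$
Then $M_i$ has $n_i$ elements and contains none of $a_0,\dots,a_i$.

As $n_0\equiv1\pmod 6$, GENERATE can put $2n_0\cdot a_0+M_0$ into $P$. In round $i<T$ of CONVERT, choose $b=a_{i+1}$ and let the arguments of `shrink` sum to $n_i$. Keep the multiset $2n_{i+1}\cdot a_{i+1}+M_{i+1}$, drop the remaining copies of $e$, and move all kept tokens back. These $n_i$ operations move all $2n_i$ tokens of $a_i$ to $Q$. The closing loop drops $M_T$.

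Now $P$ is empty, $Q=\sum_i2n_i\cdot a_i$, and $c=n_0$. Running AUDIT through $a_0,\dots,a_T$ empties everything.

**From reachability to halting.** Fix a run that reaches the target. We use three properties of the program.

- **(F1)** In CONVERT, the total number of tokens of a name never increases, and `keep(z)` and `drop(z)` decrease it for $z$. Each name chosen as $b$ undergoes `keep`.
- **(F2)** In CONVERT, a name other than the current content of $a$ can gain tokens in $Q$ only through `keep`.
- **(F3)** AUDIT adds nothing to $Q$, and each name chosen as $b$ must give up a token from $Q$.

Let $n_0$ be the number of `gen` operations and $s_0$ the initial location. Since $n_0\equiv1\pmod6$, it encodes zero counters. Define $(s_{i+1},n_{i+1})$ by the machine step above whenever $s_i$ is not halting and $25\mid n_i$. Let $a_i$ be the content of $a$ at stage $i$ of CONVERT.

We show by induction that, if CONVERT reaches stage $i$, then $(s_i,n_i)$ is defined and the following hold.

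1. At stage $i$ of CONVERT, $s=s_i$ and $a_0,\dots,a_i$ are distinct. The name $a_i$ has $2n_i$ tokens, and the names outside $\{a_0,\dots,a_i\}$ have $n_i$ tokens in total. All these tokens are in $P$.
2. AUDIT reaches stage $i$ with $s=s_i$. Its preceding round, or its `load` operations if $i=0$, removed $2n_i$ tokens from $Q$ and added $n_i$ tokens to $P$, all carrying the name now in $a$.
3. For $j<i$, the name $a_j$ has $2n_j$ tokens in $Q$ and none in $P$ at stage $j+1$ of CONVERT. It is untouched for the rest of that phase, and it is the content of $a$ at stage $j$ of AUDIT.

For $i=0$, claim (1) follows from GENERATE. Claim (2) holds because only `load` decrements $c$, which must end at zero. Claim (3) is empty. Assume the claims up to $i$.

*The audit selects $a_i$.* By (2) and (F3), the name in $a$ at stage $i$ of AUDIT had at least $2n_i$ tokens in $Q$ at the end of CONVERT. By (1) and (F1), it belongs to $\{a_0,\dots,a_i\}$. It is not $a_j$ for $j<i$, because the audit has removed all tokens of $a_j$ from $Q$ by stage $j$. So it is $a_i$. It follows that $a_i$ ends CONVERT with all its $2n_i$ tokens, and that they are all in $Q$.

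*The name $a_i$ is converted in one round.* After stage $i$ of CONVERT, $a_i$ loses no token. By (F1), it is never again chosen as $b$, kept, or dropped. By (F2), it gains nothing in $Q$ after round $i$. Thus all its tokens are in $Q$ at the end of round $i$, and it is never moved back. This gives (3) for $j=i$. It also shows that round $i$ performs exactly $n_i$ operations, since each one moves two tokens of $a_i$.

If $s_i$ is halting, there is no further stage. Suppose it is not.

*The conversion round is exact.* Let $\alpha,\lambda$ be the values chosen in round $i$ of CONVERT, and let $x$ be the sum of the arguments of `shrink`. The names $a_0,\dots,a_{i-1}$ are untouched, so $x\le n_i$ by (1). The round performs $3\lambda x$ operations `keep`, $x-6\lambda x$ operations `drop`, and some number $t\le3\lambda x$ of operations `back`. Hence
$$n_i\;=\;x-3\lambda x+t\;\le\;x\;\le\;n_i .$$
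So $x=n_i$, and every kept token is moved back. In particular, $\alpha\equiv n_i\pmod{150}$. The round therefore performs the correct machine step, with $n_{i+1}=\lambda n_i$.

Its name $b=a_{i+1}$ differs from $a_0,\dots,a_i$ and ends with $2n_{i+1}$ tokens. The names outside $\{a_0,\dots,a_{i+1}\}$ end with $n_{i+1}$ tokens in total. All these tokens are in $P$. This is (1) for $i+1$.

*The audit round is exact.* At stage $i$ of AUDIT, $a_i$ has $n_i$ tokens in $P$ and none in $Q$. By (F3), it is never chosen again. To reach the target, round $i$ must therefore remove all its tokens. So the arguments of `pass` sum to $n_i$, and the round uses the same $\alpha$ and $\lambda$. This is (2) for $i+1$.

The induction is complete. CONVERT leaves its while-loop at some stage $T$, so $s_T$ is the halting location. ∎

### 6.4 Proof of Corollary 2.3

We simulate the data VASS above with one worker. The bags $P,Q$ become keyed task types, and $c$ becomes a type without a key. Global variables store the state and the transition being executed.

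An unkeyed *driver* task guesses transitions and handles one token at a time. To add a token, it spawns the corresponding task and a new driver. To remove a token, it records the required type and key, and finishes. The next task picked compares itself with this record and, if they match, spawns the driver. Any task picked out of turn sets a flag, after which every task finishes without spawning or changing the state. At the target location, the driver stops respawning. The buffer can be drained in this state, with the flag unset, exactly when the target is reachable.

For fair termination, initially spawn one more unkeyed task, the *watchdog*. If it is picked at the target location with the flag unset, it respawns itself. Otherwise, it sets the flag. Runs that set the flag are finite. A fair infinite run must pick the watchdog and every leftover token. Such a run thus exists exactly when the target is reachable.

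Finally, consider a non-recursive program with one keyed type. Its global variables and the local states of its $N$ workers, including context-switch counts, fit into finitely many locations and registers. Its buffer consists of one bag and finitely many plain counters. Draining is therefore decidable by Theorem 2.1. ∎

## 7 Discussion

Reachability for Petri nets with unordered data is undecidable, and the boundary lies between one and two unbounded data places. Since restricting a net to finitely many names gives an ordinary VASS, it also follows that the number of names needed to reach a target has no computable bound. The undecidability proof uses only equality and disequality. It therefore applies to every infinite data domain in which these tests are available.

Our termination proof gives no complexity bound for one bag. The problem contains VASS reachability and is thus Ackermann-hard [16, 21]. We do not know whether it is harder. We also leave open the case of a single keyed task type for fair termination, and for draining with recursive, context-bounded tasks.
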